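\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[linktocpage=true,colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}

\begin{document}
\title[Isoperimetric foliations and rotating black holes]{The isoperimetric problem in manifolds with a constant mean curvature foliation, and in rotating black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{isoperimetric inequality, constant mean curvature foliation, Kerr and Myers--Perry black holes}
\subjclass[2020]{53C42, 49Q20, 53C12, 83C57}

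\begin{abstract}
We prove a comparison theorem for foliations by closed hypersurfaces of constant mean curvature: three pointwise inequalities transfer the isoperimetric property from one such foliation to another. The leaves need not be umbilical or equidistant, no conformal vector field is required, and the competitors need not be star-shaped. As an application, we extend Bray's solution of the isoperimetric problem in the Schwarzschild manifold to rotating black holes. We determine the isoperimetric hypersurfaces of every volume in the Myers--Perry black holes with equal angular momenta, for all spins up to and including the extremal one, and in an open set of black holes which contains the slowly rotating Kerr family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The isoperimetric problem has been solved for all volumes in rather few Riemannian manifolds. Bray \cite{Bray} solved it in the Schwarzschild manifold by mapping that manifold to a cone. His method was extended to other warped products by Bray and Morgan \cite{BM}, by Corvino, Gerek, Greenberg and Krummel \cite{CGGK} and by Howe \cite{Howe}. For classification results in such spaces see Brendle \cite{Bre} and Brendle and Eichmair \cite{BE}. Guan and Li \cite{GL}, and then Guan, Li and Wang \cite{GLW}, used a volume preserving flow to prove isoperimetric inequalities for star-shaped hypersurfaces in space forms and in warped products. Further results with rotational symmetry are in \cite{Cha,Ban}. Very recently Kalaj \cite{Kal} treated the noncompact symmetric spaces of rank one, and Espinar and Mira \cite{EsM} the Heisenberg space. In asymptotically Schwarzschild manifolds of positive mass, Eichmair and Metzger \cite{EM} showed without any symmetry that the constant mean curvature spheres of Huisken and Yau \cite{HY} are isoperimetric. Their theorem concerns large volumes only.

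Li and Pan \cite{LP} went beyond warped products. They considered manifolds with a conformal vector field orthogonal to a foliation by closed umbilical hypersurfaces of constant mean curvature. Under curvature assumptions, they proved that the leaves minimize area among star-shaped hypersurfaces enclosing the same volume. They conjectured that the leaves of any such umbilical foliation are isoperimetric. Some hypothesis must be added, since the slices of a warped product can be unstable. The underlying question is when the leaves of a constant mean curvature foliation solve the isoperimetric problem.

We give a sufficient condition which applies to an arbitrary foliation of this kind. One reason to drop umbilicity is that it is not available in rotating black holes. There, as far as we know, the isoperimetric problem had not been solved for all volumes at any nonzero spin.

Let $B$ be a closed connected manifold of dimension $n\ge2$, let $I$ be an open interval, and let $M=I\times B$ carry the metric
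\begin{equation}\label{metric}
g=N^2ds^2+g_s .
\end{equation}
Here the lapse $N$ is a positive function on $M$, and $g_s$ is the metric of the leaf $\Sigma_s=\{s\}\times B$. Any foliation by the connected fibers of a proper submersion onto an interval takes this form after following its orthogonal trajectories. Denote by $dA_s$ the area measure of $\Sigma_s$, by $A(s)$ its total mass, and by $dV=N\,ds\,dA_s$ the volume measure. The mean curvature $H$ of the leaves is given by
\begin{equation}\label{Hdef}
\partial_s\,dA_s=HN\,dA_s .
\end{equation}
We speak of a \emph{CMC foliation} if $H$ depends only on $s$. We allow all areas and volumes to be weighted by one smooth positive density on $M$, in which case \eqref{Hdef} defines $H$.

Put $\Omega_t=\{s<t\}$. A closed embedded hypersurface $\Sigma\subset M$, connected or not, is \emph{enclosing} if it bounds a smooth domain $\Omega$ with $\Omega_{s_-}\subset\Omega\subset\Omega_{s_+}$ for some $s_\pm\in I$. There is then a unique $s^*\in I$ such that $\Omega\setminus\Omega_{s^*}$ and $\Omega_{s^*}\setminus\Omega$ have equal volume. The foliation is \emph{isoperimetric} if
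\[
\Area(\Sigma)\ge A(s^*)
\]
for every enclosing $\Sigma$. It is \emph{uniquely isoperimetric} if, moreover, equality holds only for $\Sigma=\Sigma_{s^*}$.

Our main result compares two foliated metrics on $I\times B$. Quantities belonging to the second one, the model, carry a hat.

\begin{theorem}\label{comparison}
Let $g$ and $\hat g$ be metrics of the form \eqref{metric}, possibly with densities, for both of which the leaves form a CMC foliation. Assume that the model foliation is isoperimetric and that $\hat H$ is nonincreasing. Suppose that the following hold pointwise on $B$:
\begin{itemize}
\item[(i)] $dA_s\ge d\hat A_s$ for all $s$;
\item[(ii)] $N^2|\omega|^2_{g_s}\,dA_s\ge\hat N^2|\omega|^2_{\hat g_s}\,d\hat A_s$ for all $s$ and all covectors $\omega$ on $B$;
\item[(iii)] for all $s\ne t$,
\[
\frac{H(t)-H(s)}{s-t}\,N\,dA_s\le\frac{\hat H(t)-\hat H(s)}{s-t}\,\hat N\,d\hat A_s .
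\]
\end{itemize}
Then the foliation of $(M,g)$ is isoperimetric. If $\hat H$ is strictly decreasing and the inequality in \textup{(iii)} is strict, it is uniquely isoperimetric.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] The second variation of $\Sigma_s$ with normal speed $Nf$ is
\[
\int_{\Sigma_s}\big(N^2|\nabla f|^2+H'Nf^2\big)\,dA_s .
\]
Conditions (ii) and (iii) compare its two terms with those of the model, and condition (i) controls competitors which fold over. So the theorem can be read as a global, nonlinear form of Sturm comparison.
\item[(2)] In the comparison arguments of \cite{Bray,BM}, the area of a competitor is compared with its area in the model. We first subtract the flux of the unit normal of the leaves, as in a calibration argument (compare \cite{DP}), and compare only the remainder. This is what permits a lapse that varies along the leaves.
\end{itemize}
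\end{remark}

With a conical model, Theorem \ref{comparison} gives the following criterion.

\begin{theorem}\label{criterion}
Let $(M,g)$ have a CMC foliation as in \eqref{metric}. Let $dm$ be a smooth positive measure on $B$. Let $\gamma_s$ be a smooth family of metrics on $B$ with $\Ric_{\gamma_s}\ge(n-1)\gamma_s$, each of whose volume measures is a constant multiple of $dm$. Suppose that there is a smooth function $\phi>0$ on $I$ with $\phi'>0$ such that
\begin{itemize}
\item[(a)] $dA_s\ge\phi^n\,dm$ and $\partial_s\,dA_s\le(\phi^n)'\,dm$;
\item[(b)] $N^2|\omega|^2_{g_s}\,dA_s\ge\phi^{n-2}(\phi')^2|\omega|^2_{\gamma_s}\,dm$ for all covectors $\omega$;
\item[(c)] $\phi H$ is nondecreasing.
\end{itemize}
Then the foliation is isoperimetric. It is uniquely isoperimetric if $\phi H$ is strictly increasing.
\end{theorem}

For equidistant leaves, this follows from two curvature inequalities.

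\begin{theorem}\label{equidistant}
Let $g=d\ell^2+g_\ell$, with no density, and let the leaves have constant mean curvature $H(\ell)>0$. If
\begin{equation}\label{twoconditions}
H'+\frac{H^2}{n}\ge0\qquad\text{and}\qquad \Ric_{g_\ell}\ge(n-1)\frac{H^2}{n^2}\,g_\ell ,
\end{equation}
then the foliation is isoperimetric. It is uniquely isoperimetric if the first inequality is strict.
\end{theorem}

\begin{remark}
For concentric Euclidean spheres both inequalities are equalities, and uniqueness fails. For rotationally symmetric metrics, Theorem \ref{equidistant} is due to Bray and Morgan \cite{BM}. It also covers $d\ell^2+\phi^2\gamma_\ell$ whenever $\phi>0$ is convex, $0<\phi'\le1$, and $\gamma_\ell$ is any path of metrics with $\Ric\ge n-1$ and a fixed volume form. These leaves are umbilical only where $\partial_\ell\gamma_\ell=0$.
\end{remark}

We turn to black holes. Let $p=\lfloor(n+1)/2\rfloor$. Write the points of $S^n$ as $y=(y_1,\dots,y_p)\in\mathbb C^p$ if $n$ is odd. If $n$ is even, add a real coordinate $y_0$, put $a_0=0$, and include $i=0$ in the sums below. Given a mass parameter $\mu>0$ and rotation parameters $\mathbf a=(a_1,\dots,a_p)$, set
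\[
W=\varrho^{n-1}\prod_{i=1}^p\Big(1+\frac{a_i^2}{\varrho^2}\Big),\qquad
\Theta=\sum_i\frac{\varrho^2|y_i|^2}{\varrho^2+a_i^2},\qquad
\vartheta=\sum_i a_i\operatorname{Im}(\bar y_i\,dy_i).
\]
The Boyer--Lindquist time slice of the Myers--Perry black hole \cite{MP} is $(\varrho_+,\infty)\times S^n$ with the metric
\begin{equation}\label{MP}
g_{\mathbf a}=\frac{\Theta W}{W-\mu}\,d\varrho^2+\sum_i(\varrho^2+a_i^2)|dy_i|^2+\frac{\mu}{\Theta W}\,\vartheta^2 .
\end{equation}
The horizon radius $\varrho_+>0$ is the largest root of $W=\mu$. The black hole is subextremal if this root is simple, and extremal otherwise. For $n=2$, \eqref{MP} is the Kerr metric of mass $\mu/2$, and for $\mathbf a=0$ it is the Schwarzschild metric. Enclosing hypersurfaces are those which surround the horizon.

\begin{theorem}\label{equalspin}
Let $n=2k+1\ge3$ and $\mathbf a=(a,\dots,a)$, where $\mu\ge(k+1)^{k+1}k^{-k}a^{2k}$. This is the whole range in which there is a horizon, the extremal case included. Then the Berger spheres $\{\varrho=\mathrm{const}\}$ form a uniquely isoperimetric foliation of \eqref{MP}.
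\end{theorem}

\begin{theorem}\label{kerr}
Let $n\ge2$ and $\mu>0$. Let $\mathbf a^0=0$, or let $n$ be odd and $\mathbf a^0=(a,\dots,a)$ be subextremal. There is $\varepsilon_0>0$ such that, for $|\mathbf a-\mathbf a^0|<\varepsilon_0$, the whole exterior region \eqref{MP} has a uniquely isoperimetric foliation by spheres of constant mean curvature.

In particular, in a slowly rotating Kerr black hole the isoperimetric problem has exactly one solution for every volume, and the solutions foliate the manifold from the horizon to infinity.
\end{theorem}

\begin{remark}
Our conditions are sufficient and are not claimed to be necessary. They do not contain the star-shaped inequalities of \cite{GLW,LP} in their full range of metrics, and they do not characterize the foliations for which the conjecture of \cite{LP} holds. The constant $\varepsilon_0$ is not explicit, and we have not been able to reach all Kerr black holes.
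\end{remark}

This leaves the following problem.

\medskip
\textbf{Conjecture.} The conclusion of Theorem \ref{kerr} holds for every subextremal Kerr black hole.
\medskip

The paper is arranged as follows. In \S\ref{prelim} we introduce the excess of a hypersurface relative to a foliation and show that it is monotone in the metric. Theorem \ref{comparison} is proved in \S\ref{seccomp}, and Theorem \ref{criterion} in \S\ref{seccone}. In \S\ref{secequi} we treat equidistant foliations and prove Theorems \ref{equidistant} and \ref{equalspin}. In \S\ref{seckerr} we construct the foliation of Theorem \ref{kerr} and verify the criterion for it.

\section{Riemannian manifolds admitting a CMC foliation}\label{prelim}

\subsection{Preliminaries}
Fix a smooth positive measure $dm$ on $B$ and write $dA_s=J\,dm$. Let $\cN=N^{-1}\partial_s$ be the unit normal of the leaves. Since $dV=NJ\,ds\,dm$, the divergence of $\cN$ with respect to $dV$ is
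\begin{equation}\label{div}
\operatorname{div}\cN=\frac{\partial_sJ}{NJ}=H .
\end{equation}
Let $\Sigma=\partial\Omega$ be enclosing, with outward unit normal $\nu$ and area measure $d\sigma$. We write $\chi$ and $\chi_t$ for the characteristic functions of $\Omega$ and $\Omega_t$. The difference $\chi-\chi_t$ has compact support, and
\begin{equation}\label{sign}
\chi-\chi_t\ge0\ \text{ on }\{s>t\},\qquad \chi-\chi_t\le0\ \text{ on }\{s<t\}.
\end{equation}
The number $s^*$ is determined by $\int_M(\chi-\chi_{s^*})\,dV=0$.

\subsection{The excess}
Define the excess of $\Sigma$ by
\[
E(\Sigma)=\int_\Sigma\big(1-\langle\cN,\nu\rangle\big)\,d\sigma .
\]

\begin{lemma}\label{identity}
For every $t\in I$,
\begin{equation}\label{areaidentity}
\Area(\Sigma)=A(t)+E(\Sigma)+\int_M(\chi-\chi_t)H\,dV .
\end{equation}
In particular,
\begin{equation}\label{leafidentity}
A(t')=A(t)+\int_M(\chi_{t'}-\chi_t)H\,dV .
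\end{equation}
\end{lemma}

\begin{proof}
Choose $s_-<t$ so that $\Sigma\subset\{s>s_-\}$. Apply the divergence theorem to $\cN$ on $\Omega\setminus\Omega_{s_-}$ and on $\Omega_t\setminus\Omega_{s_-}$, and subtract. By \eqref{div},
\[
\int_\Sigma\langle\cN,\nu\rangle\,d\sigma-A(t)=\int_M(\chi-\chi_t)H\,dV .
\]
This is \eqref{areaidentity}. A leaf has zero excess, which gives \eqref{leafidentity}.
\end{proof}

\begin{lemma}\label{monotone}
Under conditions \textup{(i)} and \textup{(ii)} of Theorem \ref{comparison}, every enclosing hypersurface satisfies $E(\Sigma)\ge\hat E(\Sigma)$.
\end{lemma}

\begin{proof}
Let $f$ be a defining function of $\Sigma$ which is negative in $\Omega$. Write $df=x\,ds+\omega$, where $x=\partial_sf$ and $\omega$ is a covector on $B$. Let $d\lambda$ be the measure on $\Sigma$ determined by $ds\,dm=df\,d\lambda$. None of these objects depends on the metric. We have
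\[
d\sigma=NJ|df|_g\,d\lambda=J\sqrt{x^2+N^2|\omega|_{g_s}^2}\;d\lambda,\qquad
\langle\cN,\nu\rangle\,d\sigma=Jx\,d\lambda .
\]
With $Q=JN^2|\omega|^2_{g_s}$, it follows that
\[
E(\Sigma)=\int_\Sigma e(J,Q)\,d\lambda,\qquad e(J,Q)=\sqrt{J^2x^2+JQ}-Jx .
\]
The function $e$ is nondecreasing in $Q$. It is also nondecreasing in $J$. Indeed, for $Q>0$,
\[
\frac{\partial e}{\partial J}=\frac{2Jx^2+Q}{2\sqrt{J^2x^2+JQ}}-x\ge0,
\]
because $(2Jx^2+Q)^2=4x^2(J^2x^2+JQ)+Q^2$. The case $Q=0$ follows by continuity. Conditions (i) and (ii) say exactly that $J\ge\hat J$ and $Q\ge\hat Q$.
\end{proof}

\section{The comparison theorem}\label{seccomp}

An enclosing hypersurface is matched with one leaf by the volume $dV$, and in general with a different leaf by $d\hat V$. To pass from one to the other, we replace $H$ by a monotone envelope. For $t\in I$ define
\[
\Phi_t(s)=\max_{[t,s]}H\quad\text{if }s\ge t,\qquad \Phi_t(s)=\min_{[s,t]}H\quad\text{if }s\le t .
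\]
The function $\Phi_t$ is continuous and nondecreasing, and
\begin{equation}\label{envelope}
(s-t)\big(\Phi_t(s)-H(s)\big)\ge0 .
\end{equation}

\begin{lemma}\label{envelopelemma}
If $\hat H$ is nonincreasing and \textup{(iii)} holds, then for all $s\ne t$,
\begin{equation}\label{envcomp}
\frac{\Phi_t(s)-H(s)}{s-t}\,N\,dA_s\le\frac{\hat H(t)-\hat H(s)}{s-t}\,\hat N\,d\hat A_s .
\end{equation}
The inequality is strict if $\hat H$ is strictly decreasing and \textup{(iii)} is strict.
\end{lemma}

\begin{proof}
Let $s>t$, and choose $t'\in[t,s]$ with $\Phi_t(s)=H(t')$. If $t'=s$, the left side of \eqref{envcomp} vanishes. The right side is nonnegative, and it is positive if $\hat H$ is strictly decreasing. If $t'<s$, then (iii) for the pair $(s,t')$ gives
\[
\big(H(t')-H(s)\big)N\,dA_s\le\big(\hat H(t')-\hat H(s)\big)\hat N\,d\hat A_s\le\big(\hat H(t)-\hat H(s)\big)\hat N\,d\hat A_s .
\]
The first inequality is strict if (iii) is.

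For $s<t$, choose $t'\in[s,t]$ with $\Phi_t(s)=H(t')$. The case $t'=s$ is as before. If $t'>s$, then
\[
\big(H(s)-H(t')\big)N\,dA_s\le\big(\hat H(s)-\hat H(t')\big)\hat N\,d\hat A_s\le\big(\hat H(s)-\hat H(t)\big)\hat N\,d\hat A_s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Let $\Sigma=\partial\Omega$ be enclosing. Define $s^*$ and $t$ by
\[
\int_M(\chi-\chi_{s^*})\,dV=0,\qquad \int_M(\chi-\chi_t)\,d\hat V=0 .
\]
The model is isoperimetric, so the model area of $\Sigma$ is at least $\hat A(t)$. By Lemma \ref{identity} in the model and the choice of $t$,
\[
\hat E(\Sigma)\ge-\int_M(\chi-\chi_t)\hat H\,d\hat V=\int_M(\chi-\chi_t)\big(\hat H(t)-\hat H\big)\,d\hat V .
\]
Lemma \ref{monotone}, Lemma \ref{envelopelemma} and \eqref{sign} now give
\begin{equation}\label{key}
E(\Sigma)\ge\int_M(\chi-\chi_t)\big(\hat H(t)-\hat H\big)\,d\hat V\ge\int_M(\chi-\chi_t)(\Phi_t-H)\,dV .
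\end{equation}
Inserting this in \eqref{areaidentity}, we obtain
\[
\Area(\Sigma)\ge A(t)+\int_M(\chi-\chi_t)\Phi_t\,dV .
\]
Since $\Phi_t$ is nondecreasing, the choice of $s^*$ and \eqref{sign} imply
\[
\int_M(\chi-\chi_{s^*})\Phi_t\,dV=\int_M(\chi-\chi_{s^*})\big(\Phi_t-\Phi_t(s^*)\big)\,dV\ge0 .
\]
Therefore
\[
\Area(\Sigma)\ge A(t)+\int_M(\chi_{s^*}-\chi_t)\Phi_t\,dV\ge A(t)+\int_M(\chi_{s^*}-\chi_t)H\,dV=A(s^*).
\]
The second inequality uses \eqref{envelope} and \eqref{sign} for the domain $\Omega_{s^*}$. The final equality is \eqref{leafidentity}.

If $\Area(\Sigma)=A(s^*)$, then equality holds throughout \eqref{key}. When \eqref{envcomp} is strict, this forces $\chi=\chi_t$ almost everywhere. Hence $\Sigma=\Sigma_t$ and $t=s^*$.
\end{proof}

\section{Conical models}\label{seccone}

Let $\cI:[0,1]\to[0,\infty)$ be the normalized isoperimetric profile of the unit sphere $S^n$. Thus a cap of volume $\alpha|S^n|$ has boundary area $\cI(\alpha)|S^n|$. We use the L\'evy--Gromov inequality \cite[Appendix C]{Gro}: if $(B,\gamma)$ is closed and connected with $\Ric_\gamma\ge(n-1)\gamma$, then every smooth domain $D\subset B$ satisfies
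\begin{equation}\label{LG}
\frac{\Area_\gamma(\partial D)}{\operatorname{Vol}_\gamma(B)}\ge\cI\Big(\frac{\operatorname{Vol}_\gamma(D)}{\operatorname{Vol}_\gamma(B)}\Big).
\end{equation}

When $\gamma_s$ is constant, the next proposition is the isoperimetric inequality for cones of Morgan and Ritor\'e \cite{MR}. The proof is the symmetrization argument of \cite{Ros,MHH}. We include it because the metric of the fiber varies.

\begin{proposition}\label{cone}
Let $\gamma_s$, $dm$ and $\phi$ be as in the first four sentences of Theorem \ref{criterion}; conditions \textup{(a)--(c)} are not needed. Give the metric
\[
\hat g=(\phi')^2ds^2+\phi^2\gamma_s
\]
the density for which $d\hat A_s=\phi^n\,dm$. Then the leaves form an isoperimetric CMC foliation with $\hat H=n/\phi$.
\end{proposition}

\begin{proof}
The formula for $\hat H$ follows from \eqref{Hdef}. Multiplying the density by a constant, we may assume that $m(B)=1$. Use $\rho=\phi(s)$ as a coordinate, so that $\hat g=d\rho^2+\rho^2\gamma$ and $d\hat V=\rho^n\,d\rho\,dm$.

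Let $\Sigma=\partial\Omega$ be enclosing, and let $P$ be its model area. Let $\alpha(\rho)$ be the $m$-measure of the slice of $\Omega$ at height $\rho$. Extend $\alpha$ to $(0,\infty)$ by $1$ below $\phi(I)$ and by $0$ above it. The leaf of equal volume has radius $\rho_*$, where $\rho_*^{n+1}=(n+1)\int_0^\infty\alpha\rho^n\,d\rho$. We must show that $P\ge\rho_*^n$.

Take $\xi,\zeta\in C_c^\infty(0,\infty)$ with $\zeta\ge0$ and $\xi^2+\zeta^2\le1$. By the Cauchy--Schwarz inequality,
\[
P\ge\int_\Sigma\Big(\xi\langle\partial_\rho,\nu\rangle+\zeta\sqrt{1-\langle\partial_\rho,\nu\rangle^2}\Big)\,d\hat\sigma .
\]
The first term integrates to $\int_0^\infty(\rho^n\xi)'\alpha\,d\rho$ by the divergence theorem. Almost every slice of $\Omega$ is smooth by Sard's theorem. So the coarea formula and \eqref{LG} bound the second term from below by $\int_0^\infty\rho^{n-1}\zeta\,\cI(\alpha)\,d\rho$. In the variable $\tau=\log\rho$, this reads
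\begin{equation}\label{weak}
P\ge\int_{\mathbb R}\Big((e^{n\tau}\xi)'\alpha+e^{n\tau}\zeta\,\cI(\alpha)\Big)\,d\tau .
\end{equation}

Let $\alpha_\delta$ and $\beta_\delta$ be the convolutions in $\tau$ of $\alpha$ and $\cI(\alpha)$ with a mollifier supported in $[-\delta,\delta]$. Apply \eqref{weak} to the translates of $(\xi,\zeta)$ and average. We get
\[
\int e^{n\tau}(-\xi\alpha_\delta'+\zeta\beta_\delta)\,d\tau\le e^{n\delta}P .
\]
Taking the supremum over $(\xi,\zeta)$ gives $\int e^{n\tau}\sqrt{(\alpha'_\delta)^2+\beta_\delta^2}\,d\tau\le e^{n\delta}P$. The functions $\beta_\delta-\cI(\alpha_\delta)$ are uniformly bounded, are supported in a fixed compact interval, and tend to zero almost everywhere. Hence
\begin{equation}\label{mollified}
\limsup_{\delta\to0}\int e^{n\tau}\sqrt{(\alpha_\delta')^2+\cI(\alpha_\delta)^2}\,d\tau\le P .
\end{equation}

Let $D_\delta\subset\mathbb R^{n+1}$ meet the sphere of radius $e^\tau$ in the cap of relative volume $\alpha_\delta(\tau)$ about a fixed half-axis. Let $\theta(\tau)$ be the angular radius of this cap. Away from the axis, which is $\mathcal H^n$-null, $\partial D_\delta$ is the hypersurface of revolution generated by the graph of $\theta$ over $\{0<\alpha_\delta<1\}$. There $\alpha_\delta'=\cI(\alpha_\delta)\theta'$. Thus $\mathcal H^n(\partial D_\delta)$ is at most $|S^n|$ times the integral in \eqref{mollified}, while
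\[
\operatorname{Vol}(D_\delta)=|S^n|\int\alpha_\delta\rho^n\,d\rho\longrightarrow\frac{|S^n|}{n+1}\rho_*^{n+1}.
\]
The Euclidean isoperimetric inequality for $D_\delta$ and \eqref{mollified} give $P\ge\rho_*^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We apply Theorem \ref{comparison} with the model of Proposition \ref{cone}, for which $\hat H=n/\phi$ is strictly decreasing. Condition (i) is the first half of (a), and (ii) is (b). For $s\ne t$, condition (c) gives
\[
\frac{H(t)-H(s)}{s-t}\le\frac{\phi(s)/\phi(t)-1}{s-t}\,H(s),
\]
with strict inequality if $\phi H$ is strictly increasing. The fraction on the right is positive. By \eqref{Hdef} and the second half of (a), we have $HN\,dA_s\le n\phi^{n-1}\phi'\,dm$. Hence
\[
\frac{H(t)-H(s)}{s-t}\,N\,dA_s\le\frac{1}{s-t}\Big(\frac n{\phi(t)}-\frac n{\phi(s)}\Big)\phi'(s)\phi(s)^n\,dm ,
\]
which is (iii).
\end{proof}

\section{Equidistant foliations and equal angular momenta}\label{secequi}

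\begin{proof}[Proof of Theorem \ref{equidistant}]
Since $N=1$ and $H$ is constant on the leaves, \eqref{Hdef} shows that $dm=dA_\ell/A(\ell)$ does not depend on $\ell$. Put
\[
\phi=A^{1/n},\qquad\gamma_\ell=\frac{H^2}{n^2}\,g_\ell .
\]
Then $\phi'=\phi H/n>0$, and $\Ric_{\gamma_\ell}\ge(n-1)\gamma_\ell$ by \eqref{twoconditions}. Conditions (a) and (b) of Theorem \ref{criterion} hold with equality. Finally, $(\phi H)'=\phi(H'+H^2/n)$, which gives (c) and the statement on uniqueness.
\end{proof}

Now let $n=2k+1$ and $\mathbf a=(a,\dots,a)$. Put $r^2=\varrho^2+a^2$, and let $\eta=\sum_i\operatorname{Im}(\bar y_i\,dy_i)$ be the Hopf form of $S^n$. Then \eqref{MP} becomes (compare \cite{KLR})
\begin{equation}\label{berger}
g=\frac{dr^2}{F}+r^2\big(g_{S^n}+b\,\eta^2\big),\qquad b=\frac{\mu a^2}{r^{n+1}},\qquad F=1-\frac{\mu}{r^{n-1}}+b .
\end{equation}
The Schwarzschild metric in any dimension is the case $b=0$ of \eqref{berger}, with $k=(n-1)/2$. Everything below applies to it as well.

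For $a\ne0$, the equation $F=0$ says that $r^{2k+2}/(r^2-a^2)=\mu$. On $r>|a|$, the left side has the minimum value $(k+1)^{k+1}k^{-k}a^{2k}$, attained at $kr^2=(k+1)a^2$. This explains the range in Theorem \ref{equalspin}. It also shows that the largest root $r_+$ satisfies $kr_+^2\ge(k+1)a^2$, with equality only in the extremal case. Hence
\[
q=\frac{\mu}{r^{n-1}}\Big(1-\frac{(k+1)a^2}{kr^2}\Big)
\]
is positive for $r>r_+$. Direct calculation gives
\begin{equation}\label{Fq}
F=1-\frac bk-q,\qquad r\,\frac{dF}{dr}=2kq .
\end{equation}
In particular, $0\le b<k$ for $r>r_+$. Let $\ell$ be arc length in the radial direction, so that $dr/d\ell=\sqrt F$.

\begin{lemma}\label{MPlemma}
The leaves of \eqref{berger} have constant mean curvature $H>0$. With $K=(1-b/k)/r^2$, they satisfy
\begin{equation}\label{MPineq}
\Ric_{g_\ell}\ge(n-1)K\,g_\ell,\qquad \frac{H^2}{n^2}\le K-\frac q{r^2},\qquad
\frac{d}{d\ell}\big(A^{1/n}H\big)\ge c_n\,\frac qr ,
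\end{equation}
where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
The Berger metric $g_{S^n}+b\eta^2$ has Ricci eigenvalues $2(k-b)$ in the horizontal directions and $2k(1+b)$ in the Hopf direction \cite[\S9.G]{Bes}. This gives the first inequality.

The area measure of a leaf is $r^n\sqrt{1+b}$ times that of the unit sphere. Since $r\,db/dr=-2(k+1)b$,
\[
H=\frac{\sqrt F}{r}\Big(n-\frac{(k+1)b}{1+b}\Big)=\frac{\sqrt F}{r}\cdot\frac{n+kb}{1+b}.
\]
Thus $0<H\le n\sqrt F/r$, and the second inequality follows from \eqref{Fq}.

Next,
\[
A^{1/n}H=|S^n|^{1/n}\sqrt F\,\psi(b),\qquad\psi(b)=(n+kb)(1+b)^{\frac1{2n}-1}.
\]
For $0\le b\le k$ we have $n+kb\le(k+1)^2$, and so
\[
(1+b)(n+kb)\frac{\psi'(b)}{\psi(b)}=\frac{n+kb}{2n}-(k+1)<0 .
\]
Since $b$ is nonincreasing in $r$, the factor $\psi(b)$ is nondecreasing in $r$, and it is at least $\psi(k)>0$. Finally, $d\sqrt F/d\ell=kq/r$ by \eqref{Fq}. This proves the third inequality.
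\end{proof}

\begin{proof}[Proof of Theorem \ref{equalspin}]
We have $\frac{d}{d\ell}(A^{1/n}H)=A^{1/n}\big(\frac{dH}{d\ell}+\frac{H^2}{n}\big)$. By Lemma \ref{MPlemma}, both inequalities in \eqref{twoconditions} therefore hold for $r>r_+$, and the first is strict. So Theorem \ref{equidistant} applies. In the extremal case the interval of $\ell$ is the whole line, which that theorem allows.
\end{proof}

\section{Kerr and nearby Myers--Perry black holes}\label{seckerr}

Let $\mathbf a^0$ be as in Theorem \ref{kerr}, and put $\varepsilon=|\mathbf a-\mathbf a^0|$. We may assume that $\varepsilon>0$. From now on $r,b,q,K$ and $\ell$ refer to the background metric $g^0=g_{\mathbf a^0}$. Its leaves have metric $g^0_s$, area $A_0$ and mean curvature $H_0$. The letters $c$ and $C$ denote positive constants independent of $\varepsilon$. Since the background is subextremal,
\begin{equation}\label{margin}
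q\ge c\,r^{1-n},\qquad c\le r^2K\le1\qquad\text{on }[r_+,\infty).
\end{equation}

\subsection{Doubling across the horizon}
For $\varepsilon$ small, the largest root $\varrho_+$ of $W=\mu$ is simple and depends smoothly on $\mathbf a$. Substitute $\varrho=\varrho_++x^2$ in \eqref{MP}. Then $g_{\mathbf a}$ extends to a smooth metric on $\mathbb R\times S^n$ which depends smoothly on $\mathbf a$. It is invariant under the reflection $x\mapsto-x$ and under the antipodal map $y\mapsto-y$.

On the doubled background, let $\ell$ be the signed distance from the horizon, and define $s$ by $\ell=\sinh s$. With $\lambda=\cosh s$,
\[
g^0=\lambda^2ds^2+g^0_s .
\]
The ratio $r/\lambda$ is bounded above and below. The metric $\lambda^{-2}g^0$ is uniformly equivalent to $g_{\rm cyl}=ds^2+g_{S^n}$ and has bounded derivatives of every order.

For a tensor $T$, we write $T=O(f)$ if $T$ and its derivatives up to a fixed finite order are bounded by $Cf$ with respect to $g_{\rm cyl}$. We begin with as many derivatives as we like and need only two at the end.

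\begin{lemma}\label{close}
After a diffeomorphism of $\mathbb R\times S^n$ which commutes with the reflection and with the antipodal map,
\begin{equation}\label{closeeq}
\lambda^{-2}(g_{\mathbf a}-g^0)=O(\varepsilon\lambda^{-n-1}).
\end{equation}
\end{lemma}

\begin{proof}
For large $\varrho$, use the coordinates $z_i=(\varrho^2+a_i^2)^{1/2}y_i$ on $\mathbb R^{n+1}$. The Euclidean metric is $|dz|^2=\Theta\,d\varrho^2+\sum_i(\varrho^2+a_i^2)|dy_i|^2$. Hence
\[
g_{\mathbf a}=|dz|^2+\frac{\mu\Theta}{W-\mu}\,d\varrho^2+\frac{\mu}{\Theta W}\,\vartheta^2 .
\]
The quantities $\varrho/|z|$, $\Theta$ and $W/|z|^{n-1}$ are smooth functions of $z/|z|$ and of the $a_i^2/|z|^2$. They equal $1$ when the latter vanish. Moreover, $|\vartheta|\le C/|z|$. It follows that
\[
g_{\mathbf a}=|dz|^2+\frac{\mu}{|z|^{n-1}-\mu}\,(d|z|)^2+e_{\mathbf a},
\]
where the $j$-th derivatives in $z$ of $e_{\mathbf a}$ and of $\partial_{\mathbf a}e_{\mathbf a}$ are bounded by $C_j|z|^{-n-1-j}$. Thus \eqref{closeeq} holds near infinity if we identify the two manifolds by the coordinates $z$.

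On compact sets, \eqref{closeeq} holds if we identify them by the coordinates $(x,y)$. On a fixed annulus in each end, the two identifications agree for $\mathbf a=\mathbf a^0$ and depend smoothly on $\mathbf a$. So they differ there by $O(\varepsilon)$. Join them by a cutoff in $|x|$ along the short geodesics of $g_{\rm cyl}$. For small $\varepsilon$ this gives a diffeomorphism with the stated symmetries.
\end{proof}

\subsection{Construction of the foliation}

\begin{proposition}\label{foliation}
For $\varepsilon$ small, the exterior region of $g_{\mathbf a}$ is isometric to $(0,\infty)\times S^n$ with a metric $N^2ds^2+g_s$ whose leaves have constant mean curvature, and
\begin{equation}\label{folest}
\lambda^{-1}N=1+O(\varepsilon\lambda^{-n-1}),\qquad \lambda^{-2}(g_s-g_s^0)=O(\varepsilon\lambda^{-n-1}).
\end{equation}
\end{proposition}

\begin{proof}
Let $X^j$ be the space of even functions of mean zero in $C^{j,1/2}(S^n)$. For $t\in\mathbb R$ and small $u\in X^{j+2}$, consider the graph $s=t+u(y)$ in the metric $\lambda(t)^{-2}g_{\mathbf a}$. Let $\mathcal F_{t,\mathbf a}(u)\in X^j$ be its mean curvature minus the average of that function over $S^n$.

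We have $\mathcal F_{t,\mathbf a^0}(0)=0$ for all $t$. The derivative of $\mathcal F_{t,\mathbf a^0}$ at $0$ is the rescaled Jacobi operator
\[
L_t=\lambda(t)^2\Big(-\Delta_{g_t^0}+\frac{dH_0}{d\ell}\Big).
\]
Its potential is constant on the leaf, and the leaf measure is a multiple of the round one. So $L_t$ maps $X^{j+2}$ to $X^j$.

Let $\nu_1$ be the least nonzero eigenvalue of $-\Delta_{g^0_t}$ on even functions. Lichnerowicz's estimate and \eqref{MPineq} give $\nu_1\ge nK$. The inequality $g^0_t\le(1+b)r^2g_{S^n}$ gives $\nu_1\ge2(n+1)/((1+b)r^2)$. By Lemma \ref{MPlemma}, we also have $-dH_0/d\ell\le H_0^2/n\le n(K-q/r^2)\le n/r^2$. Hence
\[
r^2\Big(\nu_1+\frac{dH_0}{d\ell}\Big)\ge\max\Big\{nq,\ \frac{2(n+1)}{1+b}-n\Big\}\ge c .
\]
For the last inequality, use \eqref{margin} when $r$ is bounded and $b\to0$ when $r$ is large. By Schauder theory, $L_t:X^{j+2}\to X^j$ has an inverse which is bounded uniformly in $t$.

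The maps $\mathcal F_{t,\mathbf a^0}$ have bounded derivatives in $(t,u)$, uniformly in $t$. By \eqref{closeeq}, $\mathcal F_{t,\mathbf a}$ differs from them, together with its derivatives, by at most $C\varepsilon\lambda(t)^{-n-1}$. The implicit function theorem therefore applies for all $t$ with one bound on $\varepsilon$. It gives a unique small solution $u_t$ of $\mathcal F_{t,\mathbf a}(u_t)=0$, and $\|u_t\|\le C\varepsilon\lambda(t)^{-n-1}$.

Now differentiate the equation in $t$. Every $t$-derivative of $\mathcal F_{t,\mathbf a^0}$ vanishes at $u=0$, so the same bound holds for the $t$-derivatives of $u_t$. In particular $|\partial_tu_t|<1$, and the graphs foliate $\mathbb R\times S^n$. They are smooth by elliptic regularity. Uniqueness and the reflection symmetry give $u_0=0$, so the leaf $t=0$ is the horizon.

Pull the metric back by $(s,y)\mapsto(s+u_s(y),y)$. The leaves are now the level sets of $s$. The estimate \eqref{closeeq} still holds, because $\log\lambda$ and $\lambda^{-2}g^0$ have bounded derivatives. The direction orthogonal to the leaves is $\partial_s+Z$, where $Z=O(\varepsilon\lambda^{-n-1})$ is tangent to $S^n$. This bound is integrable in $s$. Hence the equation $\partial_sY=Z(s,Y)$ has a solution consisting of diffeomorphisms $Y(s,\cdot)$ of $S^n$ which tend to the identity as $s\to\infty$. For $s\ge0$ they differ from the identity by $O(\varepsilon\lambda^{-n-1})$. Pulling back by $(s,y)\mapsto(s,Y(s,y))$ removes the mixed terms of the metric and gives \eqref{folest}.
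\end{proof}

\subsection{The isoperimetric inequality}

\begin{proof}[Proof of Theorem \ref{kerr}]
We check the hypotheses of Theorem \ref{criterion} on $I=(0,\infty)$, where $\lambda$ is comparable to $e^s$. Let $dm$ be the round probability measure on $S^n$, and put $\gamma_s=Kg_s^0$. By \eqref{MPineq}, $\Ric_{\gamma_s}\ge(n-1)\gamma_s$. The volume measure of $\gamma_s$ is a constant multiple of $dm$. Write $dA_s=J\,dm$. By \eqref{folest} and \eqref{div},
\begin{equation}\label{JH}
J=A_0+O(\varepsilon e^{-s}),\qquad H=H_0+O(\varepsilon e^{-(n+2)s}).
\end{equation}
Define $\phi$ by
\[
\phi^n=A_0-\Lambda\varepsilon e^{-s}.
\]
Fix $\Lambda$ so large that $|J-A_0|$ and $|\partial_sJ-A_0'|$ are both at most $\Lambda\varepsilon e^{-s}$. Then (a) holds. For small $\varepsilon$ we have $\phi>0$ and $\phi'>0$. With $\phi_0=A_0^{1/n}$, we also have
\begin{equation}\label{phiest}
\phi/\phi_0=1+O(\varepsilon e^{-(n+1)s}).
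\end{equation}

For (b), recall that $\phi_0'/\phi_0=\lambda H_0/n$ is bounded and that $\lambda^2K$ is bounded above and below. By \eqref{folest}, \eqref{JH} and \eqref{phiest}, for $\omega\ne0$,
\[
\frac{\phi^{n-2}(\phi')^2|\omega|_{\gamma_s}^2}{N^2|\omega|^2_{g_s}J}\le\frac{H_0^2}{n^2K}+C\varepsilon e^{-(n+1)s}.
\]
By \eqref{MPineq} and \eqref{margin}, $H_0^2/(n^2K)\le1-q\le1-c\,e^{-(n-1)s}$. So the quotient is less than $1$ when $\varepsilon$ is small.

For (c), the last inequality in \eqref{MPineq} and \eqref{margin} give $(\phi_0H_0)'\ge c_n\lambda q/r\ge c\,e^{-(n-1)s}$. By \eqref{JH} and \eqref{phiest},
\[
(\phi H)'\ge c\,e^{-(n-1)s}-C\varepsilon e^{-(n+1)s}>0
\]
for small $\varepsilon$.

Theorem \ref{criterion} now shows that the foliation of Proposition \ref{foliation} is uniquely isoperimetric. Its leaves start at the horizon and exhaust the end, so they enclose every positive volume. The case $n=2$, $\mathbf a^0=0$ is the statement for the Kerr metric.
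\end{proof}

\end{document}
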